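\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage{hyperref}

\def\cA{\mathscr{A}}
\def\cB{\mathscr{B}}
\def\cE{\mathscr{E}}
\def\cK{\mathscr{K}}
\def\cO{\mathscr{O}}
\def\cS{\mathscr{S}}
\def\cW{\mathscr{W}}
\def\fg{\mathfrak{g}}
\def\fl{\mathfrak{l}}
\def\fn{\mathfrak{n}}
\def\fp{\mathfrak{p}}
\def\fu{\mathfrak{u}}
\def\phi{\varphi}
\def\eps{\varepsilon}
\def\subset{\subseteq}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

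\newtheorem{lemm}{Lemma}
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{conj}[lemm]{Conjecture}

\begin{document}
\title{On a conjecture of Braverman and Kazhdan}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Braverman and Kazhdan conjectured that Schwartz half-densities on the stack of $G$-bundles on a curve of genus $g\ge2$ over a local field have continuous orbital integrals on the stable locus. In characteristic zero and for every split semisimple $G$, we prove continuity under a numerical strengthening of stability whose constant is optimal, and local $L^{g+1}$-integrability on the whole stable locus. The conjecture follows for $\SL_2$, $\PGL_2$, $\SL_3$, $\SL_4$, and $\Sp_4$. We give counterexamples for $\SL_n$ for every $n\ge8$.
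\end{abstract}

\maketitle

\section{The conjecture}\label{s1}

Let $F$ be a local field of characteristic zero, archimedean or not, with modulus $|\cdot|$. Let $C$ be a smooth projective geometrically connected curve of genus $g\ge2$ over $F$ and let $G\neq1$ be a split connected semisimple group. We write $\Bun$ for the stack of $G$-bundles on $C$, $\omega$ for its canonical bundle, and $\Bun^{st}$ for its stable locus.

By a {\em chart}, we mean a smooth morphism $p\colon X\to\Bun$ from an affine variety, together with generators $\theta_X$ of $p^*\omega$ and $w$ of the relative canonical bundle $\omega_p$. For $\kappa\in{\bf C}$, the space of Schwartz $\kappa$-densities on $\Bun$ (\cite[Section~2]{bk}) is spanned by the push-forwards from charts of the sections
$$\phi=\psi\,|\theta_X|^\kappa\,|w|,$$
where $\psi$ is a Schwartz function on $X(F)$. We only use that $\psi$ is continuous, and compactly supported or rapidly decreasing. For $E\in\Bun^{st}(F)$, the fiber $X_E$ of $p$ is a smooth variety on which $w$ is a volume form, and the {\em orbital integral} of $\phi$ is\footnote{When $X$ is open in a $\GL_N$-torsor over an open substack of $\Bun$, the variety $X_E$ is open in $\GL_N$ and one integrates along the orbit of $E$.}
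$$O_\phi(E)\coloneqq\int_{X_E(F)}\phi\ \in\ |\omega_E|^\kappa .$$
Because $\Bun$ is not separated, the support of the integrand need not be compact and the integral may diverge. Continuity and local integrability of $O_\phi$ are understood after pullback to charts of $\Bun^{st}$. The following statement is \cite[Conjecture~3.5(2)]{bk}.

\begin{conj}\label{conj}
For $\kappa\ge1/2$, the integrals $O_\phi$ converge at very stable bundles and extend to continuous sections of $|\omega|^\kappa$ on $\Bun^{st}(F)$.
\end{conj}

We show that continuity is governed by a quantitative form of stability. Let $E$ be a $G$-bundle on $C$, defined over an algebraically closed extension of $F$. Call a subsheaf $W\subset\ad(E)$ {\em nilpotent} if $\ad(\xi_1)\cdots\ad(\xi_{\dim G})=0$ for all local sections $\xi_i$ of $W$, and set
$$s(E)\coloneqq\min\{-\mu(W)\mid 0\ne W\subset\ad(E)\text{ nilpotent}\},$$
where $\mu$ is the slope. Stability is equivalent to $s(E)>0$, and very stable bundles satisfy $s(E)\ge g-1$ (Lemma~\ref{lgen}). In rank $2$, the number $s(E)$ is the Segre invariant.

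\begin{theo}\label{mth}
Let $G$ be any split semisimple group and assume $\re\kappa\ge1/2$. For every $\phi$ as above, the following hold.
\begin{itemize}
\item[(a)] On the open substack of bundles $E$ such that $s(E)\ge\frac1{2\re\kappa}$, the integral $O_\phi$ converges absolutely and is continuous.
\item[(b)] On all of $\Bun^{st}(F)$, it converges absolutely almost everywhere and is locally $L^{g+1}$.
\end{itemize}
\end{theo}

For half-densities, the case on which Hecke operators act, the condition in (a) reads $s(E)\ge1$.

\begin{coro}\label{cor}
Conjecture~\ref{conj} holds, on every curve $C$, for $\SL_2$, $\PGL_2$, $\SL_3$, $\SL_4$, and $\Sp_4$. For arbitrary $G$, it holds outside a closed substack of codimension at least $2g-3$ in $\Bun^{st}$, and it holds everywhere when $\kappa\ge\frac12\dim(G/B)$, where $B$ is a Borel subgroup.
\end{coro}

The constant in Theorem~\ref{mth}(a) is the best one that is valid for all groups, and the conjecture fails even among simply connected groups.

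\begin{theo}\label{sharp}
Assume $C(F)\ne\emptyset$.
\begin{itemize}
\item[(a)] Let $\kappa\ge1/2$ and $c<\frac1{2\kappa}$ be real. There exist $n$ and $g_0$, depending only on $\kappa$ and $c$, such that for $g\ge g_0$, some $O_\phi$ tends to infinity at a stable $\PGL_n$-bundle $E$ with $s(E)\ge c$.
\item[(b)] If $8\le n\le g+2$, Conjecture~\ref{conj} is false for $G=\SL_n$ and $\kappa=1/2$.
\end{itemize}
\end{theo}

The earlier work on the conjecture concerns rank $2$. Braverman, Kazhdan, and Polishchuk proved convergence and smoothness at very stable bundles in \cite{bkp}. For $F$ nonarchimedean and odd degree, Kazhdan and Polishchuk \cite{kp} obtained continuity for $g=2$ and $\kappa=1/2$, and boundedness for $g=2$ and for nonhyperelliptic curves of genus $3$. Using Thaddeus' flips and the theorem of Aizenbud and Avni \cite{aa}, they reduced boundedness in any genus to their conjecture that the scheme of line subsheaves of degree $0$ of a stable bundle of degree $2g-1$ is irreducible of dimension $g$, with rational singularities. Debarre \cite{deb} proved that this scheme is an irreducible normal local complete intersection of dimension $g$. For square integrability and Hecke operators in rank $2$, see \cite{kp2,pol}.

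Our proof does not go through the Kazhdan--Polishchuk conjecture. The behavior of $\phi$ at infinity is read off from pairs of $G$-bundles over a discrete valuation ring with the same generic fiber. In Section~\ref{s3}, we control it by estimates of Brill--Noether type, which are proved in Section~\ref{s2}. Toroidalization then gives uniform bounds for the integrals (Section~\ref{s4}).

\section{Properties of the invariant $s(E)$ and parabolic reductions}\label{s2}

In this section, the base field is algebraically closed of characteristic zero. For a parabolic subgroup $P\subset G$, let $\Sec(E/P)$ be the scheme of sections of $E/P\to C$. A section $\sigma$ defines subbundles $\fn_\sigma\subset\fp_\sigma\subset\ad(E)$, with fibers the nilradical and the Lie algebra of $P$. We set
$$V_\sigma\coloneqq\ad(E)/\fp_\sigma\simeq\fn_\sigma^\vee .$$
The tangent space to $\Sec(E/P)$ at $\sigma$ is $H^0(C,V_\sigma)$. Subsheaves of $\fn_\sigma$ are nilpotent, hence
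\begin{equation}\label{quot}
\text{every nonzero quotient bundle of $V_\sigma$ has slope at least $s(E)$.}
\end{equation}
Conversely, every nilpotent subsheaf is contained in some $\fn_\sigma$. Indeed, over the function field of $C$, it generates the Lie algebra of a unipotent subgroup, which lies in the unipotent radical of a rational parabolic subgroup (\cite{bt}).

\subsection{General properties}

\begin{lemm}\label{lgen}
{\rm(a)} For each real $c$, the condition $s(E)\ge c$ is open.

{\rm(b)} The bundle $E$ is stable if and only if $s(E)>0$. If it is very stable, $s(E)\ge g-1$.

{\rm(c)} The stable bundles with $s(E)<1$ have codimension at least $2g-3$.
\end{lemm}

\begin{proof}
Over a base of finite type, the subsheaves of $\ad(E)$ of slope $>-c$ are parametrized by finitely many projective Quot schemes, in which nilpotency is a closed condition. This proves (a).

If $s(E)>0$, then $\deg(V_\sigma)>0$ whenever $P\neq G$, so $E$ is stable. For the converse, we may work over $\bf C$. A stable $E$ comes from an irreducible unitary representation of the fundamental group (\cite{ram}). Therefore $H^0(C,\ad(E))=0$, and a subbundle of $\ad(E)$ of nonnegative degree comes from a monodromy-invariant subspace of the Lie algebra $\fg$ of $G$. If the subbundle were nonzero and nilpotent, the monodromy would normalize a nontrivial unipotent subgroup. It would then lie in a proper parabolic subgroup (\cite{bt}), a contradiction.

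If $W$ is nilpotent of rank $r$, the sections of $W\otimes\omega_C$ are nilpotent Higgs fields, and $h^0(W\otimes\omega_C)\ge\deg(W)+r(g-1)$. Very stable bundles have no such nonzero fields, which completes the proof of (b). If $-r<\deg(W)<0$, then $r\ge2$ and $h^0(W\otimes\omega_C)\ge r(g-2)+1\ge2g-3$. The global nilpotent cone has the same dimension as $\Bun$ (\cite{gin}), so (c) follows.
\end{proof}

\subsection{Sections of vector bundles}
The last step of the next proof is the argument used in \cite{bgn} for bundles of small slope.

\begin{lemm}\label{lsec}
Let $V\ne0$ be a vector bundle on $C$ whose nonzero quotient bundles all have slope at least $c$, where $0<c\le1$. Then $c\,h^0(V)\le\deg(V)$, with strict inequality if $c<1$, and
$$g\,\bigl(h^0(V)-\deg(V)\bigr)<(g-1)\rk(V).$$
\end{lemm}

\begin{proof}
If a nonzero section of $V$ has a zero, it spans a line subbundle $L$ of positive degree. Then $1\le h^0(L)\le\deg(L)$, so $L$ satisfies the conclusions, and we apply induction to $V/L$.

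Otherwise, setting $h\coloneqq h^0(V)$, we have an exact sequence of vector bundles $0\to\cO_C^h\to V\to Q\to0$. Since $\deg(V)>0$, we have $h<\rk(V)\le\deg(V)/c$. Since $H^0(V^\vee)=H^0(Q^\vee)=0$, the dual sequence gives
$$h\le h^1(Q^\vee)=\deg(V)+(g-1)(\rk(V)-h).$$
This reads $g(h-\deg(V))\le(g-1)(\rk(V)-\deg(V))$.
\end{proof}

\subsection{Dimension of spaces of reductions}
When $s(E)\ge1$, Lemma~\ref{lsec} bounds the dimension of $\Sec(E/P)$ at $\sigma$ by $\deg(V_\sigma)$. We will need the strict inequality. The first part of its proof follows \cite{ms,pr,hol}.

\begin{prop}\label{pdim}
If $s(E)\ge1$ and $P\ne G$, then $\dim_\sigma\Sec(E/P)<\deg(V_\sigma)$ for all $\sigma$.
\end{prop}

\begin{proof}
Set $r\coloneqq\dim(G/P)$. By \eqref{quot}, all sections satisfy $\deg(V_\sigma)\ge r$. Assume that some irreducible component $S$, whose points have degree $\delta\coloneqq\deg(V_\sigma)$, has dimension at least $\delta$. Choose it with $\delta$ minimal.

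We first show that $S$ is projective. If not, its boundary in the space of stable maps to $E/P$ has dimension at least $\delta-1$, since it is the pullback of the divisor of singular curves. A boundary point consists of a section of degree $\delta'$ and of $k\ge1$ trees of rational curves in fibers, of anticanonical degrees $e_1,\dots,e_k>0$, with $\delta=\delta'+\sum e_i$. Genus $0$ stable maps to $G/P$ of degree $e_i$, with one marked point sent to a given point, depend on $e_i-2$ parameters (\cite{fp}). By minimality of $\delta$, the boundary has dimension at most
$$(\delta'-1)+\sum_i(1+e_i-2)\le\delta-2,$$
a contradiction.

By the rigidity lemma, the evaluation $S\to(E/P)_x$ at a point $x\in C$ contracts no curve, so it is finite. Hence $\dim(S)=\delta=r$. By Lemma~\ref{lsec}, $S$ is smooth, with tangent spaces $H^0(C,V_\sigma)$. By \eqref{quot}, each $V_\sigma$ is semistable of slope $1$. It therefore contains $\cO_C(x)$ for only finitely many $x$, so $H^0(C,V_\sigma)\otimes\cO_C\to V_\sigma$ is generically an isomorphism. Its dual induces a surjection
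$$H^1(C,\fn_\sigma)\longrightarrow H^1(C,\cO_C)\otimes T_{S,\sigma}^\vee$$
between spaces of dimension $gr$. Let $\fn\subset\fp$ be the universal bundles on $C\times S$, let $\fl\coloneqq\fp/\fn$, and let $\pi\colon C\times S\to S$ be the projection. We have obtained
\begin{equation}\label{r1}
\pi_*\fn=0\qquad\text{and}\qquad R^1\pi_*\fn\simeq(\Omega^1_S)^{\oplus g}.
\end{equation}
A nonzero central element of the Levi algebra defines a section of $\fl$. Since $H^0(C,\ad(E))=0$, we have $\pi_*\fp=0$, so this section has a nonzero coboundary in $R^1\pi_*\fn$. Thus $H^0(S,\Omega^1_S)\ne0$.

We finish by proving that $S$ is a Fano variety, which is incompatible with this nonvanishing. The Levi bundle of each $\sigma\in S$ is semistable: a destabilizing reduction would refine $\sigma$ to a reduction $\sigma'$ with $\deg(\fn_{\sigma'})>-r$ and $\rk(\fn_{\sigma'})>r$, contradicting $s(E)\ge1$. So $\fl$ is a family of semistable vector bundles with trivial determinant (\cite{rr}). The class $\Theta\coloneqq-c_1(R\pi_*\fl)=-\pi_*\mathrm{ch}_2(\fl)$ is nef, being the pullback of the ample theta class on their moduli space (\cite{dn}).

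The bundle $\ad(E)$ comes from $C$ and is filtered by $\fn$, $\fl$, $\fn^\vee$. Hence $2\,\mathrm{ch}_2(\fn)+\mathrm{ch}_2(\fl)=0$. Grothendieck--Riemann--Roch and \eqref{r1} now give, numerically,
$$-gK_S=c_1(R\pi_*\fn)=\tfrac12\Theta+(g-1)\,c_1(\fn^\vee\vert_{\{x\}\times S}).$$
The last Chern class is the pullback of $-K_{G/P}$ by a finite morphism, so $-K_S$ is ample.
\end{proof}

\section{Two models of the same bundle}\label{s3}

We fix charts $p\colon X\to\Bun$ and $Y\to\Bun^{st}$, with $Y$ connected, and a connected component $I$ of $X\times_{\Bun}Y$. It is an affine variety, smooth over $Y$, say of relative dimension $d$. The form $w$ generates $\omega_{I/Y}$, and $u\coloneqq\theta_X/\theta_Y$ is a unit on $I$.

A {\em boundary valuation} is a divisorial valuation $\nu$ of $F(I)$ that has a center on $X$ and on $Y$, but none on $I$. Fix one, with ring $R$, uniformizer $t$, residue field $k$, and center $y\in Y$. Let $D_F$ be the $R$-module of $F$-derivations $\partial$ of $R$ such that $\partial t\in tR$. Let $D\subset D_F$ be the submodule of those that vanish on $F(Y)$. It is free; let $\partial_1,\dots,\partial_d$ be a basis. We set
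\begin{gather*}
a\coloneqq\nu\bigl(w(\partial_1,\dots,\partial_d)\bigr),\qquad b\coloneqq\nu(u),\\
j\coloneqq\length\Coker(D_F\to T_Y\otimes R).
\end{gather*}
The goal of this section is the following estimate, in which $E_y$ is the bundle parametrized by $y$.

\begin{prop}\label{pval}
One has $b>0$ and $(g+1)(a+\frac b2)+j>0$. If $s(E_y)\ge c$, with $0<c\le1$, one also has $a+\frac b{2c}>0$.
\end{prop}

\subsection{The adjoint lattices}
The charts $Y$ and $X$ give two $G$-bundles on the regular surface $C_R$, identified outside the special fiber $C_k$. Their adjoint bundles $\cA$ and $\cA'$ are lattices in $\cA[1/t]$, both self-dual for the Killing form $(\ ,\ )$. An intersection of two locally free lattices is reflexive, hence locally free. An inclusion into a locally free lattice can be checked at the generic point $\eta$ of $C_k$.

Let $\widetilde\cO$ be the completed strict henselization of $\cO_{C_R,\eta}$. By the Cartan decomposition, there are a trivialization of the first bundle over $\widetilde\cO$ and a cocharacter $\lambda$ of $G$, with weight spaces $\fg_i\subset\fg$, such that the second bundle is the translate of the first by $t^\lambda$. In particular,
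\begin{equation}\label{cartan}
\cA\otimes\widetilde\cO=\bigoplus_i\fg_i\otimes\widetilde\cO,\qquad\cA'\otimes\widetilde\cO=\bigoplus_i\fg_i\otimes t^i\widetilde\cO.
\end{equation}
We have $\lambda\ne0$. Otherwise, the isomorphism between the two bundles would extend over $\eta$, hence over $C_R$ since $G$ is affine, and $\nu$ would have a center on $I$.

For a coherent sheaf $M$ on $C_R$ killed by a power of $t$, let $h^i(M)$ be the $R$-length of $H^i(M)$, let $\rk(M)$ be the length of $M_\eta$, and set $\deg(M)\coloneqq\chi(M)+(g-1)\rk(M)$. Rank and degree are additive and have their usual meanings on $C_k$.

Set $\cB\coloneqq\cA\cap\cA'$. The dual lattice $\cB^\vee$ contains $\cA+\cA'$, with equality at $\eta$. We define
$$M\coloneqq\cA/\cB\simeq(\cA+\cA')/\cA',\qquad Q\coloneqq\cB^\vee/(\cA+\cA'),\qquad\ell\coloneqq h^0(Q).$$
The sheaf $Q$ has finite support.

\begin{lemm}\label{ldeg}
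One has $b=\chi(\cA/\cB)-\chi(\cA'/\cB)=2\deg(M)+\ell$.
\end{lemm}

\begin{proof}
The sections $\theta_Y$ and $\theta_X$ generate $\det R\Gamma(\cA)$ and $\det R\Gamma(\cA')$ respectively. We have $\det R\Gamma(\cB)=t^{\chi(\cA/\cB)}\det R\Gamma(\cA)$, and similarly for $\cA'$. This gives the first equality. The two quotients have the same rank by \eqref{cartan}, so $b=\deg(M)-\deg(\cA'/\cB)$.

The sheaf $\cA'/\cB$ has no nonzero subsheaf with finite support, so the kernels of the powers of $t$ filter it by vector bundles on $C_k$. The functor $\mathscr{E}xt^1(-,\cO_{C_R})$ dualizes these bundles, because $C_k$ has trivial normal bundle. It sends $\cA'/\cB$ to $\cB^\vee/\cA'$. Hence $-\deg(\cA'/\cB)=\deg(\cB^\vee/\cA')=\deg(M)+\ell$.
\end{proof}

\subsection{An isotropy property}
Each $\partial\in D_F$ extends to a derivation of $\cO_{C_R}$ that kills $\cO_C$. A {\em $\partial$-connection} on a sheaf of modules is an additive endomorphism satisfying the Leibniz rule for $\partial$. Let $\nabla$ and $\nabla'$ be local $\partial$-connections on $\cA$ and $\cA'$ that are compatible with the brackets. Their difference is a linear derivation of $\cA[1/t]$, so
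\begin{equation}\label{xi}
\nabla-\nabla'=\ad(\xi)
\end{equation}
for a unique local section $\xi$ of $\cA[1/t]$.

The next lemma says that these sections fill at most half of $Q$. This is what allows us to reach $\kappa=1/2$. It is suggested by the fact that affine Schubert varieties have canonical singularities (see \cite[Section~5]{bk}), which we do not use.

\begin{lemm}\label{liso}
There is a coherent sheaf $\cS$, with $\cA+\cA'\subset\cS\subset\cB^\vee$, that contains all the sections $\xi$ in \eqref{xi}, for all $\partial\in D_F$, and satisfies $h^0(\cS/(\cA+\cA'))\le\ell/2$.
\end{lemm}

\begin{proof}
We join the two lattices by elementary modifications, as in \cite{lan}. Choose $m$ such that $\fg_i=0$ for $|i|>m$ and set $\cW_q\coloneqq\cA\cap t^q\cA'$ for $|q|\le m$. Then $\cW_{-m}=\cA$, $\cW_m=t^m\cA'$, and $t\cW_q\subset\cW_{q+1}\subset\cW_q$. We define
$$\cS\coloneqq\Bigl\{\xi\in\cA[1/t]\Bigm|\ad(\xi)\in\sum_q\mathscr{E}nd(\cW_q)\Bigr\}\supseteq\cA+\cA'.$$

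The sheaf $\cW_q/\cW_{q+1}$ has projective dimension at most $1$, so it is a vector bundle on $C_k$. Locally, $\cW_q$ therefore has a basis from which one gets a basis of $\cW_{q+1}$ by multiplying some vectors by $t$. Since $\partial t\in tR$, the $\partial$-connection $\nabla_q$ that kills this basis preserves both $\cW_q$ and $\cW_{q+1}$. Any two consecutive terms of the sequence $\nabla,\nabla_{-m},\dots,\nabla_{m-1},\nabla'$ thus preserve a common $\cW_q$. So the section $\xi$ in \eqref{xi} lies in $\cS$.

Over $\widetilde\cO$, we have
\begin{equation}\label{endw}
\End(\cW_q\otimes\widetilde\cO)=\bigoplus_{i,i'}\Hom(\fg_i,\fg_{i'})\otimes t^{n_q(i,i')}\widetilde\cO,
\end{equation}
where $n_q(i,i')\coloneqq\max(0,q+i')-\max(0,q+i)=-n_q(i',i)$. As $q$ increases, $n_q(i,i')$ moves monotonically from $0$ to $i'-i$. Hence $\End(\cW_{q,\eta})\subset\End(\cA_\eta)+\End(\cA'_\eta)$. Applying the $G$-equivariant orthogonal projection $\End(\fg)\to\ad(\fg)$, we get $\cS_\eta=\cA_\eta+\cA'_\eta$. Therefore $\cS\subset\cB^\vee$.

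Let $x$ be a closed point of $C_k$, let $A\coloneqq\cO_{C_R,x}$, and set
$$H\coloneqq\mathrm{Frac}(A)/(A_\eta+A[1/t])=H^2_x(A).$$
This is the injective hull of the residue field of $A$. For $\xi,\zeta\in\cB^\vee_x$, write $\xi=\alpha+\alpha'$, with $\alpha\in\cA_\eta$ and $\alpha'\in\cA'_\eta$. Let $\langle\xi,\zeta\rangle\in H$ be the class of $(\alpha,\zeta)$. It is well defined, because $\alpha$ is unique modulo $\cB_\eta$. It is also the class of $-(\alpha',\zeta)$, because $(\xi,\zeta)\in A[1/t]$. It follows that it vanishes when $\xi$ or $\zeta$ lies in $\cA_x$ or in $\cA'_x$. We obtain an $A$-bilinear pairing $Q_x\times Q_x\to H$.

This pairing is nondegenerate. Indeed, assume $\langle\xi,-\rangle=0$. Letting $\zeta$ run through a basis of $\cB_x^\vee$, we can write $\alpha=\beta+\beta'$, with $\beta\in\cB_\eta$ and $\beta'\in\cB_x[1/t]$. Then $\beta'\in\cA_\eta\cap\cA_x[1/t]=\cA_x$, and likewise $\xi-\beta'=\alpha'+\beta\in\cA'_x$. So $\xi$ vanishes in $Q_x$. By Matlis duality, an isotropic submodule of $Q_x$ has at most half its length.

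It remains to prove $\langle\xi,\zeta\rangle=0$ for $\xi,\zeta\in\cS_x$. Write $\ad(\xi)=\sum e_q$ and $\ad(\zeta)=\sum f_q$, with $e_q,f_q\in\End(\cW_{q,x})$. Over $\widetilde\cO$, let the superscripts $+$ and $-$ denote the parts of $\lambda$-weight $\ge0$ and $<0$. By \eqref{cartan}, $\alpha-\xi^+\in\cB\otimes\widetilde\cO$, hence
$$(\alpha,\zeta)\equiv(\xi^+,\zeta)=\sum_{q,q'}\mathrm{tr}(e_q^+f_{q'})\pmod{\widetilde\cO}.$$
By \eqref{endw} and monotonicity, $\mathrm{tr}(e_q^+f_{q'})\in\widetilde\cO$ if $q\ge q'$, and $\mathrm{tr}(e_q^-f_{q'})\in\widetilde\cO$ if $q\le q'$. The sum of these two traces lies in $A[1/t]$. So every term above lies in $\widetilde\cO+A[1/t]$. Since $\widetilde\cO\cap\mathrm{Frac}(A)=A_\eta$, we conclude that $(\alpha,\zeta)\in A_\eta+A[1/t]$.
\end{proof}

Set $N\coloneqq\cS/\cA'$. It contains $M$, and $N/M$ has finite support and $R$-length at most $\ell/2$. By Lemma~\ref{ldeg},
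\begin{equation}\label{degn}
\deg(N)\le b/2.
\end{equation}

\begin{lemm}\label{lres}
For $\partial\in D$, take for $\nabla$ in \eqref{xi} the connection $1\otimes\partial$ on the bundle $\cA$, which is pulled back from $C\times Y$. The classes of the sections $\xi$ modulo $\cA'$ define an $R$-linear map $\rho\colon D\to H^0(N)$. One has
$$a\ge-\length\rho(D)\qquad\text{and}\qquad j\ge h^1(N).$$
\end{lemm}

\begin{proof}
Let $0\to\cA'\to\At\to T_X\otimes\cO_{C_R}\to0$ be the pullback of the Atiyah sequence, relative to $C$, of the $G$-bundle on $C\times X$. A vector tangent to a fiber of $p$ is a tangent vector to $X$ together with a trivialization of the corresponding first-order deformation. Therefore $T\coloneqq T_p\otimes R=H^0(C_R,\At)$.

The image of $\partial\in D_F$ in $T_X\otimes R$ lifts locally to $\At$, and each lift defines a connection $\nabla'$ compatible with the bracket. Local connections $\nabla$ exist for the same reason.

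Both $D$ and $T$ are lattices in $T_{I/Y}\otimes F(I)=H^0(\At[1/t])$. As an element of this space, $\partial\in D$ is the lift that induces $1\otimes\partial$. Locally, it is therefore the sum of a section of $\At$ and of the corresponding $\xi$. So $\rho$ is the restriction to $D$ of the map $H^0(\At[1/t])\to H^0(\At[1/t]/\At)$, and its kernel is $D\cap T$. Since $w$ generates $\det(T^\vee)$,
$$a=\length\bigl(T/(D\cap T)\bigr)-\length\bigl(D/(D\cap T)\bigr)\ge-\length\rho(D).$$

The Kodaira--Spencer map $T_Y\otimes R\to H^1(\cA)$ is surjective, because $Y\to\Bun$ is smooth. So is $H^1(\cA)\to H^1(N)$, because $N/M$ has finite support. For $\partial\in D_F$, the Kodaira--Spencer class is represented by the differences between the local connections $\nabla$. Its image in $N$ is the coboundary of the cochain formed by the sections $\xi$. Thus $H^1(N)$ is a quotient of $\Coker(D_F\to T_Y\otimes R)$.
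\end{proof}

\subsection{Proof of Proposition~\ref{pval}}
For $i\ge0$, let $V_i$ be the torsion-free quotient of the sheaf $t^iM/t^{i+1}M$ on $C_k$ and let $\tau_i$ be the degree of its torsion. By \eqref{cartan}, the image of $\cB_\eta$ in $\cA_\eta/t\cA_\eta$ is a proper parabolic subalgebra: it becomes $\bigoplus_{i\le0}\fg_i$ after a field extension. It defines a $k$-point $\sigma$ of $\Sec(E_y/P)$ for some $P\ne G$, and $V_0=V_\sigma$.

Every $V_i$ is a quotient of $V_0$. As $E_y$ is stable, \eqref{quot} and Lemma~\ref{lsec} apply to the nonzero $V_i$. In particular, $\deg(M)=\sum(\deg(V_i)+\tau_i)>0$, so $b>0$.

Set $r\coloneqq\rk(N)=\sum\rk(V_i)$ and $e\coloneqq h^0(N)-\deg(N)$. Lemma~\ref{lsec} gives
$$e\le\sum_i\bigl(h^0(V_i)-\deg(V_i)\bigr)<\frac{g-1}g\,r.$$
By Lemma~\ref{lres} and \eqref{degn}, we have $a+\frac b2\ge-e$ and $j\ge h^1(N)=e+(g-1)r$. Therefore
$$(g+1)\bigl(a+\tfrac b2\bigr)+j\ge-ge+(g-1)r>0.$$

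Assume now $s(E_y)\ge c$. We have
\begin{align*}
-a\le\length\rho(D)\le h^0(N)\le h^0(M)+\frac\ell2&\le\sum_i\bigl(h^0(V_i)+\tau_i\bigr)+\frac\ell2\\
&\le\sum_i\Bigl(\frac{\deg(V_i)}c+\tau_i\Bigr)+\frac\ell2\le\frac b{2c}.
\end{align*}
Suppose that equality holds throughout. Then $c=1$ by Lemma~\ref{lsec}, and $h^0(V_\sigma)=\deg(V_\sigma)$. Moreover, $\rho(D)=H^0(N)$ contains $H^0(M)$, and $H^0(M)\to H^0(V_\sigma)$ is surjective.

Let $\partial\in D$ be such that $\rho(\partial)\in H^0(M)$. It induces a derivation $\bar\partial$ of $k$ over the residue field $F(y)$. Write the corresponding section $\xi$ as $\alpha+\alpha'$, with $\alpha\in\cA_\eta$ and $\alpha'\in\cA'_\eta$. The image of $\rho(\partial)$ in $V_{\sigma,\eta}$ is the class of $\alpha$. The connection
$$1\otimes\partial-\ad(\alpha)=\nabla'+\ad(\alpha')$$
preserves $\cA_\eta$ and $\cA'_\eta$, hence also $\cB_\eta$. Modulo $t$, this says that $1\otimes\bar\partial$ and $\ad(\alpha)$ induce the same map $\fp_{\sigma,\eta}\to V_{\sigma,\eta}$. In other words, the image of $\rho(\partial)$ in $H^0(V_\sigma)$ is the derivative of $\sigma$ along $\bar\partial$.

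Every element of $H^0(V_\sigma)$ is therefore such a derivative. It follows that the image of $\sigma$ in $\Sec(E_y/P)$ has transcendence degree at least $h^0(V_\sigma)=\deg(V_\sigma)$ over $F(y)$. This contradicts Proposition~\ref{pdim}.\qed

\section{Proof of Theorem~\ref{mth}}\label{s4}

We keep the notation $X$, $Y$, $I$, $u$, $w$, and we may assume that $\omega_Y$ has a generator $w_Y$. On $Y(F)$, the function $O_\phi/|\theta_Y|^\kappa$ is the sum, over the finitely many components $I$, of the functions
$$\Phi(y)\coloneqq\int_{I_y(F)}\psi\,|u|^\kappa\,|w|.$$

Write $X$ as the complement of a hyperplane section $H$ in a projective variety $\bar X$. Write $I$ as the complement of an effective Cartier divisor $Z$ in a variety $\bar I$ that is proper over $\bar X\times Y$.

We apply the weak toroidalization theorem \cite[Theorem~1.1]{adk} to $\bar I\to Y$ and $Z$. It provides, over $F$, projective birational morphisms $I'\to\bar I$ and $Y'\to Y$ from smooth varieties, strict normal crossing divisors $\Delta\subset I'$ and $\Delta_Y\subset Y'$, and a compatible toroidal morphism $f\colon(I',\Delta)\to(Y',\Delta_Y)$. The divisor $\Delta$ contains the preimage of $Z$, and $I'\smallsetminus\Delta\to I$ is an open embedding. Since $f$ is toroidal and the characteristic is zero, $f^{-1}(\Delta_Y)\subset\Delta$ and the sheaf
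$$\Omega\coloneqq\Omega^1_{I'}(\log\Delta)/f^*\Omega^1_{Y'}(\log\Delta_Y)$$
is locally free of rank $d$.

Let $J\ge\Delta_Y$ be the divisor of $w_Y$ as a section of $\omega_{Y'}(\Delta_Y)$, and let $\Div(w)$ be the divisor of $w$ as a rational section of $\det(\Omega)$. Suppose that a component of $\Delta$ defines a boundary valuation. At its generic point, the stalks of $T_{I'}(-\log\Delta)$ and $\Omega^\vee$ are $D_F$ and $D$, and $D_F$ surjects onto $T_{Y'}(-\log\Delta_Y)\otimes R$. Its multiplicities in $\Div(w)$, $\Div(u)$, and $f^*J$ are therefore $a$, $b$, and $j$.

We denote by $\|H\|$, $\|Z\|$, and $\|J\|$ the norms of the canonical sections of these divisors, for some continuous metrics.

\begin{lemm}\label{lint}
Let $\gamma\ge0$ be such that $a+b\re\kappa+\gamma j>0$ for all boundary valuations defined by components of $\Delta$. There exist $\eps>0$ and a dense open subset $Y^0\subset Y$, over which $Y'\to Y$ is an isomorphism, such that the function
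$$y\longmapsto\|J\|^\gamma(y)\int_{I_y(F)}|\psi|\,|u|^{\re\kappa}\,\|Z\|^{-\eps}\,|w|$$
is bounded on the intersection of $Y^0(F)$ with any compact subset of $Y(F)$.
\end{lemm}

\begin{proof}
On the preimage of $I$ in $I'$, there is a natural map from the pullback of $\Omega^1_{I/Y}$ to $\Omega$. It is an isomorphism outside $\Delta$. So, on this preimage, $\Div(w)$ is effective and supported on $\Delta$. Let $\Delta^0$ be the union of the components of $\Delta$ that are centered on $I$ and do not appear in $\Div(w)$, and let $\Delta^+$ be the union of the others.

A component that is not centered on $I$ either lies over $H$ or defines a boundary valuation. Hence, for $q$ large and $\eps$ small, the real divisor
\begin{equation}\label{gam}
\Div(w)+(\re\kappa)\Div(u)+\gamma f^*J+qH-\eps Z
\end{equation}
on $I'$ is effective and has positive coefficients along $\Delta^+$. Since $|\psi|$ is bounded by a multiple of $\|H\|^q$, we may replace it by that function.

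We claim that $\Omega^1_{I'}(\log\Delta^+)\to\Omega$ is surjective. Its cokernel is that of the residue map
$$f^*\Omega^1_{Y'}(\log\Delta_Y)\longrightarrow\bigoplus_{\Delta_i\subset\Delta^0}\cO_{\Delta_i}.$$
At a point $z$, this map is given by the multiplicities of the components $\Delta_i\ni z$ in the pullbacks of the components of $\Delta_Y$. Its surjectivity therefore depends only on the set of components of $\Delta^0$ through $z$. Moving $z$ to a generic point of their intersection, we may assume $z\notin\Delta^+$. Then $z$ lies over $I$ and $w$ generates $\det(\Omega)$ at $z$, so the pullback of $\Omega^1_I$ already surjects onto $\Omega$. This proves the claim.

Let $z\in I'(F)$ and choose local coordinates adapted to $\Delta$. By the claim, $d$ of them, say $z_1,\dots,z_d$, give a generator $\bigwedge_i z_i^{-e_i}dz_i$ of $\det(\Omega)$ on a Zariski neighborhood $U$ of $z$. Here $e_i=1$ if $z_i$ defines a component of $\Delta^+$, and $e_i=0$ otherwise. By the positivity of \eqref{gam}, on a compact neighborhood of $z$, the integrand multiplied by $\|J\|^\gamma$ is bounded by a multiple of
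$$\prod_{i=1}^d|z_i|^{\eps'-1}\,|dz_1\wedge\dots\wedge dz_d|,$$
for some $\eps'\in(0,1]$. The morphism $(f,z_1,\dots,z_d)\colon U\smallsetminus\Delta\to Y'\times{\bf A}^d$ is \'etale, so its fibers have bounded cardinalities. The displayed density is integrable on bounded subsets of $F^d$. By change of variables, the contribution of our neighborhood is bounded independently of $y$.

Since $I'\to Y$ is proper, finitely many such neighborhoods cover the preimage of a compact subset of $Y(F)$. Finally, for $y$ in a dense open subset of $Y$, the complement of $I'\smallsetminus\Delta$ in $I_y$ has dimension less than $d$, so it does not contribute.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mth}]
For (a), we assume that $s\ge c\coloneqq\frac1{2\re\kappa}$ on $Y$. By Proposition~\ref{pval}, Lemma~\ref{lint} applies with $\gamma=0$.

The map $I(F)\to Y(F)$ is a submersion. So the fiber integral of a continuous relative density with proper support over $Y(F)$ is continuous, and that of any nonnegative continuous relative density is lower semicontinuous. As $Y^0(F)$ is dense in $Y(F)$, the function in Lemma~\ref{lint} is locally bounded on the whole of $Y(F)$.

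The part of the integral $\Phi(y)$ where $\|Z\|\le\delta$ is therefore absolutely bounded by $O(\delta^\eps)$, locally uniformly in $y$. The set where $\|Z\|\ge\delta/2$ is proper over $Y(F)$. Using continuous cutoffs in $\|Z\|$, we see that $\Phi$ converges absolutely and is a locally uniform limit of continuous functions.

For (b), Proposition~\ref{pval} shows that Lemma~\ref{lint} applies with some $\gamma<\frac1{g+1}$, because $\Delta$ has finitely many components. Locally on $Y'(F)$, the density $|\Phi|^{g+1}|w_Y|$ is then bounded almost everywhere by $\|J\|^{1-\gamma(g+1)}$ times a density with simple poles along $\Delta_Y$. This is integrable, since $J\ge\Delta_Y$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The statements for arbitrary $G$ follow from Lemma~\ref{lgen} and from the fact that nilpotent subsheaves have rank at most $\dim(G/B)$. This also settles $\SL_2$ and $\PGL_2$.

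For the three other groups, we show that every stable $E$ satisfies $s(E)\ge1$. Otherwise, there is a nilpotent $W$ of slope $>-1$, which we may take to be semistable. Choose a reduction $\sigma$ with $W\subset\fn_\sigma$, for a parabolic subgroup that is as large as possible.

For $\SL_n$, with $n\le4$, the reduction is a flag in the vector bundle $E$, with successive quotients $U_1,\dots,U_l$. Each map $W\to U_{i+1}^\vee\otimes U_i$ is nonzero, since one could otherwise omit a step of the flag. Hence
\begin{equation}\label{mu}
\mu_{\max}(U_i)-\mu_{\min}(U_{i+1})>-1.
\end{equation}
By stability, $\mu_{\max}(U_1)\le-1/\rk(U_1)$ and $\mu_{\min}(U_l)\ge1/\rk(U_l)$. We distinguish three cases.
\begin{itemize}
\item If $l=2$, this contradicts \eqref{mu}, because $n\le4$.
\item If $U_1,\dots,U_{l-1}$ are line bundles, \eqref{mu} shows that they all have degree $\le-1$, and then that $\mu_{\min}(U_l)<0$, which is absurd. The case where $U_2,\dots,U_l$ are line bundles is dual.
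\item Otherwise, the ranks are $1,2,1$. Write $\deg(U_1)=-d_1$ and $\deg(U_3)=d_3$. Then $\mu_{\min}(U_2)<1-d_1\le0\le d_3-1<\mu_{\max}(U_2)$. So $U_2$ has a line subbundle of degree $\ge d_3$, with quotient of degree $\le-d_1$. The preimage of this subbundle in $E$ has degree at least $d_3-d_1$ and at least $d_1-d_3$, contradicting stability.
\end{itemize}

For $\Sp_4$, stability means that nonzero isotropic subbundles have negative degree. If $\sigma$ is a Lagrangian subbundle $U$, then $\fn_\sigma=\mathrm{Sym}^2U$ has $\mu_{\max}\le-1$. If $\sigma$ is a line subbundle $L$, then $\fn_\sigma$ is an extension of $L\otimes(L^\perp/L)$ by $L^2$. Since $\mu_{\max}(L^\perp/L)\le-\deg(L)-1$, we get again $\mu_{\max}(\fn_\sigma)\le-1$. If $\sigma$ is a flag $L\subset U$, then $W$ maps nontrivially to the line bundles of both simple roots. This gives $\deg(L)\ge\deg(U/L)\ge0$. Each case is contradictory.
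\end{proof}

\section{Proof of Theorem~\ref{sharp}}\label{s5}

We fix $x\in C(F)$ and a real number $\kappa\ge1/2$. Divergence will come from large families of subbundles.

\begin{lemm}\label{ldiv}
Let $E$ be a stable vector bundle of rank $n$, viewed as a $\PGL_n$-bundle or, if its determinant is trivial, as an $\SL_n$-bundle. Let $E_1\subset E_2\subset E$ be subbundles with $E_2/E_1\simeq\cO_C^m$. For a subspace $v\subset F^m$ of dimension $k$, with $0<k<m$, let $U_v\subset E_2$ be its preimage and set $\delta\coloneqq\deg(U_v^\vee\otimes E/U_v)$. If $2\kappa\delta\le k(m-k)$, there exists $\phi\ge0$ such that $O_\phi$ tends to infinity at $E$.
\end{lemm}

\begin{proof}
By lower semicontinuity, it is enough to obtain $O_\phi(E)=\infty$. Let $v$ vary in a big cell $S\simeq{\bf A}^{k(m-k)}$ of the Grassmannian and let $r$ be the rank of $U_v$. On $C\times S\times{\bf A}^1$, consider the vector bundle
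$$\cE_{v,\tau}\coloneqq\tau^{r-n}U_v+\tau^rE\subset E[1/\tau].$$
It has the same determinant as $E$ and is equal to $E$ for $\tau\ne0$. Choose a chart $X$ such that $X'\coloneqq X\times_{\Bun}(S\times{\bf A}^1)$ has an $F$-point over $(0,0)$. Choose a compact neighborhood $K$ of this point, and $\psi\ge0$ positive on its image in $X(F)$.

For $\tau\ne0$, the fiber $X'_{v,\tau}$ is $X_E$, so $K_{v,\tau}$ is a subset of $X_E(F)$. Since $X'\to S\times{\bf A}^1$ is smooth, its $|w|$-volume is bounded below for $(v,\tau)$ small.

The first equality of Lemma~\ref{ldeg} holds, with the same proof, for the two models $E$ and $\cE$ along $\tau=0$. The two quotients that appear there are $n$-fold extensions of $U_v^\vee\otimes E/U_v$ and of its dual. The quotient of $\theta_X$ by a fixed generator of $\omega_E$ is therefore $\tau^{2n\delta}$ times a unit on $X'$. Hence
\begin{equation}\label{mass}
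\int_{K_{v,\tau}}\phi\ge c_1|\tau|^{2n\kappa\delta},
\end{equation}
with $c_1>0$ independent of $(v,\tau)$.

In a suitable basis of $E_x$, the fiber of $\cE_{v,\tau}$ at $x$ has a frame proportional to the block matrix $\left(\begin{smallmatrix}1&0\\v&\tau^n\end{smallmatrix}\right)$, where $v$ is completed by zeros. If $K_{v,\tau}$ meets $K_{v',\tau'}$, the compactness of $K$ implies that the change of frames
$$\begin{pmatrix}1&0\\\tau^{-n}(v'-v)&(\tau'/\tau)^n\end{pmatrix}$$
lies in a fixed compact subset of $\PGL_n(F)$. So $\tau'/\tau$, $\tau/\tau'$, and $\tau^{-n}(v'-v)$ are bounded.

Let $\tau$ run through the powers of a sufficiently small element of $F^\times$. For each $\tau$, we can then choose at least $c_2|\tau|^{-nk(m-k)}$ small values of $v$, with $c_2>0$ fixed, so that all the sets $K_{v,\tau}$ are pairwise disjoint. By \eqref{mass}, each $\tau$ contributes at least $c_1c_2$ to the integral, which is therefore infinite.
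\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}(a)]
Choose $m$ so large that $d\coloneqq\lfloor\frac{m-1}{2\kappa}\rfloor$ is positive and $d/m\ge c$. Set $n\coloneqq m+1$ and $L\coloneqq\cO_C(dx)$. Let
$$0\to\cO_C^m\to E\to L\to0$$
be a general extension; it can be chosen over $F$. We prove that $s(E)\ge d/m$ when $g$ is large. Then $E$ is stable, and Lemma~\ref{ldiv} applies with $E_1=0$, $k=1$, and $\delta=d$.

Set $\fu\coloneqq L^\vee\otimes\cO_C^m\subset\ad(E)$, so that $H^1(\fu)$ parametrizes the extensions. Assume that the general extension has a nilpotent subbundle $W\subset\ad(E)$ of slope $>-d/m$. By generic smoothness, we may choose $(E,W)$ so that $W$ follows every first-order deformation of the extension class. Setting $N\coloneqq W^\vee\otimes(\ad(E)/W)$, this means that $H^1(\fu)\to H^1(N)$ is zero. If $\cK$ is the image of $\fu\to N$, we deduce
\begin{equation}\label{hk}
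h^1(\cK)\le h^0(N/\cK).
\end{equation}

In this paragraph, all bounds depend only on $m$ and $d$. The bundle $N$ is a quotient of $\mathscr{E}nd(\ad(E))$, which is filtered by line bundles of degrees at least $-2d$. So the degrees of the quotients of $N$ are bounded below. The degree of $N$ is $-(n^2-1)\deg(W)$, which is bounded above, and $\deg(\cK)\ge-dm$. Hence the degrees of the subsheaves of $N$ and of $N/\cK$ are bounded above. A globally generated sheaf satisfies $h^0\le\deg+\rk$, so $h^0(N/\cK)$ is bounded. On the other hand, $h^1(\cK)\ge g-1-\deg(\cK)$ if $\cK\ne0$. For $g$ large, \eqref{hk} thus forces $\cK=0$, that is, $[\fu,W]\subset W$.

At the generic point of $C$, the algebra $\fu$ then normalizes the Lie algebra generated by $W$. So $\fu$ and $W$ are strictly triangular in a common basis of $E$. In particular, $W$ is orthogonal to $\fu$, which means that it preserves $\cO_C^m$. Being nilpotent, it acts by zero on $L$.

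Write $W\cap\fu=L^\vee\otimes U$, where $U\subset\cO_C^m$ has rank $r$. The inclusion $[\fu,W]\subset W$ says that $W$ maps $\cO_C^m$ into $U$. Thus $W/(W\cap\fu)$ embeds in $\mathscr{H}om(\cO_C^m,U)$ and has degree at most $0$. It has rank at most $rm-r$, since it acts on $U$ by strictly triangular matrices. So $\rk(W)\le rm$ and $\deg(W)\le-rd$. This gives $\mu(W)\le-d/m$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}(b)]
Set $m\coloneqq n-2\le g$ and $L\coloneqq\cO_C(x)$. As $h^1(L^\vee)=g$, there exists $e\in H^1(L^\vee)^m$ with linearly independent components. It defines an extension $E_2$ of $\cO_C^m$ by $E_1\coloneqq L^\vee$. Let $E$ be an extension of $L$ by $E_2$ whose class lifts $e\in\Ext^1(L,\cO_C^m)$. Its determinant is trivial.

We check that $E$ is stable. By linear independence, no nonzero trivial subbundle of $\cO_C^m$ lifts to $E_2$, so all nonzero subsheaves of $E_2$ have negative degree. Dually, all nonzero quotient bundles of $E/E_1$ have positive degree. Let $U\subset E$ be a nonzero proper subbundle of nonnegative degree. It does not contain $E_1$, so $U_2\coloneqq U\cap E_2$ embeds in $\cO_C^m$. It is not contained in $E_2$, so its image in $L$ is $L(-T)$, with $T$ effective. There are two possibilities.
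\begin{itemize}
\item Either $U_2=0$ and $\deg(T)\le1$. All components of $e$ then lie in the kernel of $H^1(L^\vee)\to H^1(L^\vee(T))$. This kernel has dimension at most $1$, a contradiction.
\item Or $T=0$ and $\deg(U_2)=-1$. The class $e$ then comes from $\Ext^1(L,U_2)$, so, by linear independence, $\cO_C^m/U_2$ has no nonzero map to $\cO_C$. Its torsion-free quotient is globally generated of degree at most $1$, hence trivial, hence zero. So $U_2$ has colength $1$ in $\cO_C^m$ and contains $\cO_C^{m-1}$. This is impossible for a subsheaf of $E_2$.
\end{itemize}

We apply Lemma~\ref{ldiv} with $k=\lfloor m/2\rfloor$. The subbundles $U_v$ have degree $-1$, so $\delta=n$, and $k(m-k)=\lfloor(n-2)^2/4\rfloor\ge n$ because $n\ge8$. Very stable bundles are dense in every chart, so the resulting $O_\phi$ has no continuous extension at $E$.
\end{proof}

\begin{rema}[The groups $\SL_5$, $\SL_6$, $\SL_7$]
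For half-densities, Corollary~\ref{cor} and Theorem~\ref{sharp} decide whether Conjecture~\ref{conj} holds on all curves for every $\SL_n$ except these three groups, which we leave open. For them, the bundles of the last proof satisfy $s(E)<1$, but their families of subbundles $U_v$ are too small for Lemma~\ref{ldiv}.
\end{rema}

\begin{thebibliography}{BGN}

\bibitem[ADK]{adk} D.~Abramovich, J.~Denef, K.~Karu, Weak toroidalization over non-closed fields, {\it Manuscripta Math.} {\bf142} (2013), 257--271.

\bibitem[AA]{aa} A.~Aizenbud, N.~Avni, Representation growth and rational singularities of the moduli space of local systems, {\it Invent. Math.} {\bf204} (2016), 245--316.

\bibitem[BT]{bt} A.~Borel, J.~Tits, \'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs.~I, {\it Invent. Math.} {\bf12} (1971), 95--104.

\bibitem[BGN]{bgn} L.~Brambila-Paz, I.~Grzegorczyk, P.~E.~Newstead, Geography of Brill--Noether loci for small slopes, {\it J. Algebraic Geom.} {\bf6} (1997), 645--669.

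\bibitem[BK]{bk} A.~Braverman, D.~Kazhdan, Automorphic functions on moduli spaces of bundles on curves over local fields: a survey, {\it Proceedings of the ICM 2022}, arXiv:2112.08139.

\bibitem[BKP]{bkp} A.~Braverman, D.~Kazhdan, A.~Polishchuk, Schwartz $\kappa$-densities for the moduli stack of rank~2 bundles on a curve over a local field, arXiv:2401.01037.

\bibitem[D]{deb} O.~Debarre, On a conjecture of Kazhdan and Polishchuk, arXiv:2411.02069.

\bibitem[DN]{dn} J.-M.~Dr\'ezet, M.~S.~Narasimhan, Groupe de Picard des vari\'et\'es de modules de fibr\'es semi-stables sur les courbes alg\'ebriques, {\it Invent. Math.} {\bf97} (1989), 53--94.

\bibitem[FP]{fp} W.~Fulton, R.~Pandharipande, Notes on stable maps and quantum cohomology, {\it Proc. Sympos. Pure Math.} {\bf62}, Part~2 (1997), 45--96.

\bibitem[G]{gin} V.~Ginzburg, The global nilpotent variety is Lagrangian, {\it Duke Math. J.} {\bf109} (2001), 511--519.

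\bibitem[H]{hol} Y.~I.~Holla, Parabolic reductions of principal bundles, arXiv:math/0204219.

\bibitem[KP1]{kp} D.~Kazhdan, A.~Polishchuk, Schwartz $\kappa$-densities on the moduli stack of rank~2 bundles near stable bundles, arXiv:2408.10551.

\bibitem[KP2]{kp2} D.~Kazhdan, A.~Polishchuk, $L^2$-property for algebraic stacks over local non-archimedean fields, arXiv:2601.14557.

\bibitem[L]{lan} S.~G.~Langton, Valuative criteria for families of vector bundles on algebraic varieties, {\it Ann. of Math.} {\bf101} (1975), 88--110.

\bibitem[MS]{ms} S.~Mukai, F.~Sakai, Maximal subbundles of vector bundles on a curve, {\it Manuscripta Math.} {\bf52} (1985), 251--256.

\bibitem[P]{pol} A.~Polishchuk, Compactness of Hecke operators for $\PGL_2$-bundles over local fields, arXiv:2612.36478.

\bibitem[PR]{pr} M.~Popa, M.~Roth, Stable maps and Quot schemes, {\it Invent. Math.} {\bf152} (2003), 625--663.

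\bibitem[RR]{rr} S.~Ramanan, A.~Ramanathan, Some remarks on the instability flag, {\it T\^ohoku Math. J.} {\bf36} (1984), 269--291.

\bibitem[R]{ram} A.~Ramanathan, Stable principal bundles on a compact Riemann surface, {\it Math. Ann.} {\bf213} (1975), 129--152.

\end{thebibliography}

\end{document}
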